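\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\S}{\mathrm{S}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
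\setlist[enumerate]{label=\normalfont(\roman*)}
\numberwithin{equation}{section}

\title{The Stokes operator in two-dimensional finitely connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the exponents for which the Stokes resolvent estimate holds for solenoidal $\L^p$-data in a bounded, finitely connected planar domain. No regularity of the boundary is assumed. The estimate holds for $2\le p\le\infty$, fails for $p=1$, and holds for $1<p<2$ if and only if the Helmholtz projection is bounded on $\L^p$. Whenever it holds and $p<\infty$, the Stokes operator has a bounded $\H^\infty$-calculus and maximal regularity. Together with the recently announced proof of Brennan's conjecture, this gives the optimal universal range $4/3<p\le\infty$. We also construct a bounded, infinitely connected domain in which the estimate fails for every $p\ne2$.
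\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $\Omega\subset\IR^2$ be a bounded domain. We study the system
\begin{align}\label{Stokes}
\left\{\begin{aligned}
\lambda u-\Delta u+\nabla\phi&=f&&\text{in }\Omega,\\
\dv(u)&=0&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega
\end{aligned}\right.
\end{align}
for $\lambda$ in $\S_\theta\coloneqq\{z\ne0:|\arg z|<\pi-\theta\}$, where $0<\theta<\pi/2$. Let $\L^p_\sigma(\Omega)$, $1\le p<\infty$, and $\W^{1,2}_{0,\sigma}(\Omega)$ be the closures in $\L^p$ and $\W^{1,2}$ of the space $\C^\infty_{c,\sigma}(\Omega)$ of solenoidal test fields. The Stokes operator $A_2$ is the self-adjoint operator on $\L^2_\sigma(\Omega)$ associated with the form $\int_\Omega\nabla u\cdot\overline{\nabla v}$ on $\W^{1,2}_{0,\sigma}(\Omega)$, and $u=(\lambda+A_2)^{-1}f$ is the weak solution to~\eqref{Stokes}. We ask for which $1\le p\le\infty$ there is, for each $\theta$, a constant $C$ with
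\begin{align}\label{R}\tag{$\mathrm R_p$}
(1+|\lambda|)\|u\|_{\L^p(\Omega)}\le C\|f\|_{\L^p(\Omega)},\qquad\lambda\in\S_\theta,\ f\in\L^2_\sigma(\Omega)\cap\L^p(\Omega;\IC^2).
\end{align}

This question is tied to the Helmholtz projection $\IP$, the orthogonal projection of $\L^2(\Omega;\IC^2)$ onto $\L^2_\sigma(\Omega)$. We call $\IP$ \emph{bounded on $\L^p$} if $\|\IP F\|_{\L^p}\le C\|F\|_{\L^p}$ for $F\in\L^2\cap\L^p$. By duality, this property is the same for $p$ and its conjugate exponent $p'$. In planar Lipschitz domains, Mitrea~\cite{Mitrea} established it for $4/3-\eps<p<4+\eps$. For such $p$, Gabel and Tolksdorf~\cite{GT} proved~\eqref{R}, maximal regularity, and the boundedness of the $\H^\infty$-calculus, building on work of Shen~\cite{Shen12} and of Kunstmann and Weis~\cite{KW}.

For large $p$, the projection is not needed. Abe and Giga~\cite{AG} and Abe, Giga, and Hieber~\cite{AGH} treated $p=\infty$ in smooth domains, see also~\cite{BGMST}, and Geng and Shen~\cite{GS} reached $p=\infty$ in planar Lipschitz domains. With the interpolation theorem in Shen's recent paper~\cite{Shen26}, this gives~\eqref{R} for $4/3-\eps<p\le\infty$ in planar Lipschitz domains, which is the best previous result known to us. In the opposite direction, it is shown in~\cite{Shen26} for Lipschitz domains that~\eqref{R} fails if uniqueness fails in the Helmholtz decomposition of $\L^p$, which can happen for each $p<4/3$. It is also shown there that an estimate for all, not necessarily solenoidal, forces requires $\IP$ to be bounded. Binz and Gaudin~\cite{BiG} proved that there is no strongly continuous Stokes semigroup on $\L^1_\sigma$ in bounded $\C^{1,\alpha}$-domains.

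All of these results require at least a Lipschitz boundary. Our main theorem replaces regularity by a topological assumption and settles every exponent. We call $\Omega$ \emph{finitely connected} if $\IR^2\setminus\Omega$ has finitely many components. Slits, cusps, and fractal boundaries are allowed.

\begin{theorem}\label{Main}
Let $\Omega\subset\IR^2$ be a bounded, finitely connected domain.
\begin{enumerate}
\item The estimate~\eqref{R} holds for all $2\le p\le\infty$, with $C$ independent of $p$. If $\Omega$ is simply connected, then
\[
(\diam(\Omega)^{-2}+|\lambda|)\|u\|_{\L^p(\Omega)}\le C\|f\|_{\L^p(\Omega)}
\]
with $C$ depending only on $\theta$.
\item For $1<p<2$, the estimate~\eqref{R} holds if and only if $\IP$ is bounded on $\L^p$.
\item For $p=1$, the estimate~\eqref{R} fails.
\end{enumerate}
\end{theorem}

Suppose that $p<\infty$ and that~\eqref{R} holds. Then the operators $(\lambda+A_2)^{-1}$ restrict or extend to the resolvents of a densely defined, invertible operator $A_p$ on $\L^p_\sigma(\Omega)$, see Subsection~\ref{SecRes}. Consequently, $-A_p$ generates an exponentially stable analytic semigroup. No further restriction on $p$ is needed for the functional calculus.

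\begin{theorem}\label{Hinfty}
Let $\Omega\subset\IR^2$ be a bounded, finitely connected domain, and let $1<p<\infty$ be such that~\eqref{R} holds. Then $A_p$ has a bounded $\H^\infty$-calculus of angle zero, and it has maximal $\L^q$-regularity for all $1<q<\infty$.
\end{theorem}

To our knowledge, Theorem~\ref{Hinfty} for large $p$ and the necessity in Theorem~\ref{Main}~(ii) are new even for Lipschitz domains. For all $1<p<\infty$, maximal regularity was obtained in $\C^1$-domains by Liang~\cite{Liang}, and the $\H^\infty$-calculus in $\C^{1,\alpha}$-domains by Breit and Gaudin~\cite{BrG}.

The exponents $p<2$ that are admissible in \emph{all} of our domains are governed by the statement
\begin{align}\label{B}\tag{$\mathrm B_q$}
\varphi'\in\L^q(D)\ \text{ for every conformal map $\varphi$ of a planar domain $D$ onto the unit disc $\ID$.}
\end{align}
Brennan~\cite{Brennan} conjectured~\eqref{B} for $4/3<q<4$. Pommerenke~\cite{Pom} proved it for $4/3<q<3.399$, and a proof of the full conjecture was announced in the preprint~\cite{OAI}, see also~\cite{BIPS}. For simply connected domains, the first assertion below is in essence Hedenmalm's theorem on the Bergman projection~\cite{Hed}.

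\begin{corollary}\label{Universal}
Let $4/3<p<2$, and suppose that~\eqref{B} holds for $q=p'$. Then, in every bounded, finitely connected planar domain, $\IP$ is bounded on $\L^p$, and hence~\eqref{R} and the conclusions of Theorem~\ref{Hinfty} hold. In the slit disc, \eqref{R} fails for all $1\le p\le4/3$.
\end{corollary}

Thus~\cite{Pom} gives~\eqref{R} for $1.42\le p\le\infty$ in all these domains. With~\cite{OAI}, the exponents admissible in all of them are exactly $4/3<p\le\infty$. Nothing else in this paper depends on that preprint. Our last result shows that finite connectivity cannot be dropped.

\begin{theorem}\label{Counter}
There is a bounded domain $\Omega\subset\IR^2$ in which~\eqref{R} fails for every $p\in[1,\infty]\setminus\{2\}$.
\end{theorem}

The positive results rest on an $\L^\infty$-estimate for the stream function. As in~\cite{AGH,GS}, we localize at a large multiple of $|\lambda|^{-1/2}$ and absorb an error. Those papers control the pressure through a Neumann problem, which requires a regular boundary. We use instead the open mapping theorem for a holomorphic function whose imaginary part plays the role of the pressure.

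\section{A maximum principle for the stream function}\label{SecMax}

\noindent Except in Section~\ref{SecCounter}, the complement of $\Omega$ has the components $K_0,\dots,K_N$, where $K_0$ is unbounded, and we rescale so that $\diam(\Omega)=1$. We write
\[
\delta(x)\coloneqq\dist(x,\IR^2\setminus\Omega),\qquad m(s)\coloneqq\min(s,1/s),\qquad\nabla^\perp\coloneqq(-\partial_2,\partial_1).
\]
The norm of $\L^p(\IR^2)$ is $\|\cdot\|_p$. Functions given only on $\Omega$ are extended by zero.

\subsection{Stream functions}

Let $\cC\coloneqq\{g\in\C_c^\infty(\IR^2):\supp\nabla g\subset\Omega\}$, and let $X$ and $V$ be its closures in $\W^{1,2}(\IR^2)$ and $\W^{2,2}(\IR^2)$. Then $\nabla^\perp$ maps $\cC$, $X$, and $V$ bijectively onto $\C^\infty_{c,\sigma}(\Omega)$, $\L^2_\sigma(\Omega)$, and $\W^{1,2}_{0,\sigma}(\Omega)$. We give $X$ the inner product $(v,g)\coloneqq\int\nabla v\cdot\overline{\nabla g}$.

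If $K_j=\{a\}$ is a point, then adding $a$ to $\Omega$ changes neither $X$ nor $V$ nor $\L^p_\sigma$. Indeed, let $\eta$ be smooth with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. For smooth $g$, the function $\eta(\log|x-a|/\log\eps)(g(x)-g(a))$ tends to zero in $\W^{2,2}$ as $\eps\to0$. We may therefore assume that
\[
r_0\coloneqq\min\{1,\ \diam(K_j),\ \dist(K_i,K_j):i\ne j\}>0 .
\]
Constants in this section depend only on $\theta$ and $r_0$, unless $p$ is indicated. Notice that $N\le Cr_0^{-2}$, and that $r_0=1$ if $\Omega$ is simply connected.

Each $g\in\cC$ equals a constant $c_j(g)$ near $K_j$, and $c_0(g)=0$. Integration along parallel lines that meet $K_j$ gives $r_0|c_j(g)|\le\|\nabla g\|_1$, so $c_j$ extends to $X$. For $j\ge1$, fix a cutoff function $\zeta_j\in\cC$ that equals $1$ where $\dist(\cdot,K_j)\le r_0/4$ and $0$ where $\dist(\cdot,K_j)\ge r_0/2$. For $g\in X$ and $1\le p\le\infty$, we then have
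\[
g^\circ\coloneqq g-\sum_{j=1}^Nc_j(g)\zeta_j\in\W^{1,2}_0(\Omega),\qquad|c_j(g)|+\|g\|_p+\|\nabla g^\circ\|_p\le C\|\nabla g\|_p .
\]
The following inequalities are standard. The proof of the second one follows~\cite{Haj}.

\begin{lemma}\label{PH}
Let $x_0\in K_j$ and $\cA=\{a\le|x-x_0|<b\}$, where $0\le a<b$, and $b\le r_0/2$ if $j\ge1$. Then
\begin{alignat}{2}
\|v\|_{\L^p(\cA)}&\le2\pi b\|\nabla v\|_{\L^p(\cA)},&\qquad&1\le p<\infty,\ v\in\C^\infty(\IR^2),\ v|_{K_j}=0,\label{Poincare}\\
\|g^\circ/\delta\|_p&\le C_p\|\nabla g\|_p,&&1<p\le\infty,\ g\in X.\label{Hardy}
\end{alignat}
The constant $C_p$ is uniform for $p\ge2$.
\end{lemma}

\begin{proof}
Since $K_j$ is connected, every circle about $x_0$ of radius less than $b$ meets $K_j$. Integration along these circles gives~\eqref{Poincare}.

Let $v\in\C_c^\infty(\Omega)$ and $x\in\Omega$. Let $x_0$ be a point nearest to $x$ in $\IR^2\setminus\Omega$ if $\delta(x)\le r_0/4$, and in $K_0$ otherwise. Then $r\coloneqq|x-x_0|\le C\delta(x)$. The value $v(x)$ differs from the mean of $v$ over $B(x,r)$ by at most $Cr\mathcal M(\nabla v)(x)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. By~\eqref{Poincare} on $B(x_0,2r)$, the mean obeys the same bound. Hence $|v|\le C\delta\mathcal M(\nabla v)$. This extends by density to $v=g^\circ$, and~\eqref{Hardy} follows.
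\end{proof}

Let $\varrho_t\ge0$ be a standard radial mollifier supported in $B(0,t)$, and put $\chi_t\coloneqq\varrho_t*1_{\{\delta>3t\}}$. Then $\chi_t=0$ on $\{\delta\le2t\}$, $\chi_t=1$ on $\{\delta\ge4t\}$, and $|\nabla^k\chi_t|\le C_kt^{-k}$. For $g\in X$ and $0<t\le1$, define
\[
E_tg\coloneqq\varrho_t*(\chi_tg^\circ)+\sum_{j=1}^Nc_j(g)\zeta_j\in\cC .
\]
The function $(E_tg)^\circ$ vanishes on $\{\delta\le t\}$. By~\eqref{Hardy}, both $t^{-1}\|(1-\chi_t)g^\circ\|_p$ and $\|\nabla(\chi_tg^\circ)\|_p$ are at most $C\|\nabla g\|_p$ for $p\ge2$. The usual mollifier estimates therefore give
\begin{align}\label{Approx}
t^{-1}\|g-E_tg\|_p+\|\nabla E_tg\|_p+t\|\Delta E_tg\|_p\le C\|\nabla g\|_p,\qquad2\le p\le\infty .
\end{align}
If $2\le p<\infty$ and $\nabla g\in\L^p$, it follows that $\nabla E_tg\to\nabla g$ weakly in $\L^p$ as $t\to0$. Thus $\L^p_\sigma(\Omega)=\L^2_\sigma(\Omega)\cap\L^p$ for these $p$.

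\subsection{Local estimates}

For $\lambda\in\S_\theta$, we always write
\[
t\coloneqq\min(1,|\lambda|^{-1/2}).
\]
Given $h\in\L^2(\Omega)$, let $w=T_\lambda h\in V$ be the solution to
\begin{align}\label{Weak}
\int\nabla^2w\cdot\overline{\nabla^2\varphi}+\lambda\int\nabla w\cdot\overline{\nabla\varphi}=-\int_\Omega h\,\overline{\Delta\varphi},\qquad\varphi\in V.
\end{align}
We have $|a+\lambda b|\ge c(a+|\lambda|b)$ for $a,b\ge0$. Hence the Lax--Milgram lemma applies, and the inequalities of Poincar\'e and Sobolev give
\begin{align}\label{Energy}
\|w\|_\infty+t^{-1}\|\nabla w\|_2+\|\nabla^2w\|_2\le C\|h\|_2 .
\end{align}
The function $w$ is continuous on $\IR^2$ and equals $c_j(w)$ on $K_j$. The first integral in~\eqref{Weak} equals $\int\Delta w\,\overline{\Delta\varphi}$, so $T_\lambda(\lambda\psi-\Delta\psi)=\psi$ for $\psi\in V$. For $g\in X$ and $\psi\in V$, we obtain
\begin{align}\label{Identity}
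(\lambda+A_2)^{-1}\nabla^\perp g=\nabla^\perp T_\lambda g,\qquad\lambda T_\lambda g=\psi+T_\lambda\big(\lambda(g-\psi)+\Delta\psi\big).
\end{align}
Our boundary estimate uses Widman's hole-filling technique~\cite{Widman}.

\begin{lemma}\label{Boundary}
There is $\alpha\in(0,1/2]$ such that, for $h\in\L^\infty(\Omega)$, $w=T_\lambda h$, $x_0\notin\Omega$, and $|x-x_0|\le R\le r_0/8$,
\[
|w(x)-w(x_0)|\le C|x-x_0|^{1+\alpha}R^{-\alpha}\big\{(R^{-1}+t^{-1})\|w\|_\infty+R\|h\|_\infty\big\}.
\]
\end{lemma}

\begin{proof}
Put $v\coloneqq w-w(x_0)$, $B_r\coloneqq B(x_0,r)$, $e\coloneqq|\nabla^2v|^2+|\lambda||\nabla v|^2$, and $I(r)\coloneqq\int_{B_r}e$. For $r\le R$, let $\eta\in\C_c^\infty(B_{2r})$ be a standard cutoff function with $\eta=1$ on $B_r$. The disc $B_{2r}$ meets only one $K_j$, so $\eta^4v\in V$. Testing~\eqref{Weak} with this function and using Young's inequality, we find
\begin{align}\label{Cacc}
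\int\eta^4e\le C\int_{B_{2r}\setminus B_r}\Big\{\frac{\eta^2|\nabla v|^2}{r^2}+\Big(\frac1{r^4}+\frac{|\lambda|}{r^2}\Big)|v|^2\Big\}+Cr^2\|h\|_\infty^2 .
\end{align}
By density, \eqref{Poincare} with $p=2$ applies to $v$ and to $\nabla v$. The integral on the right is thus at most $C(I(2r)-I(r))$. It follows that $I(r)\le2^{-2\alpha}I(2r)+r^2\|h\|_\infty^2$ for some $\alpha\in(0,1/2]$, and iteration yields
\[
I(r)\le C(r/R)^{2\alpha}\big(I(R)+R^2\|h\|_\infty^2\big),\qquad r\le R.
\]
An integration by parts gives $r^{-2}\int\eta^2|\nabla v|^2\le\eps\int\eta^4|\nabla^2v|^2+C_\eps r^{-4}\int_{B_{2r}}|v|^2$. Inserting this into~\eqref{Cacc} with $r=R$, we get
\[
I(R)\le C(R^{-2}+t^{-2})\|w\|_\infty^2+CR^2\|h\|_\infty^2 .
\]
Finally, Sobolev's inequality and~\eqref{Poincare} show that $\sup_{B_r}|v|\le CrI(r)^{1/2}$. Take $r=|x-x_0|$.
\end{proof}

Let $G$ be the decaying fundamental solution of $\mu-\Delta$, where $\mu\in\S_\theta$, and let $s=|\mu|^{-1/2}$. Then $|\nabla G(y)|\le C|y|^{-1}\mathrm e^{-c|y|/s}$, see~\cite[Lem.~2.5]{GT}. Integration gives
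\begin{align}\label{Kernel}
\|G\|_1+s\|\nabla G\|_1\le Cs^2,\qquad|G(y)|+s|\nabla G(y)|\le C\mathrm e^{-c|y|/s}\quad\text{if }|y|\ge s/2 .
\end{align}

\begin{lemma}\label{Interior}
Let $\mu\in\S_\theta$, $s=|\mu|^{-1/2}\le r$, and $B=B(x,2r)$. Suppose that $v,k\in\L^\infty(B)$ and that $U\coloneqq v-\mu^{-1}(\Delta v+k)$ is harmonic in $B$. Then $v\in\C^1(B)$ and
\[
|v(x)-U(x)|+s|\nabla v(x)|\le C\Big\{\frac sr\|v\|_{\L^\infty(B)}+s^2\|k\|_{\L^\infty(B)}\Big\}.
\]
\end{lemma}

\begin{proof}
Since $\Delta v$ is locally bounded, $v\in\C^1(B)$. On $B(x,r)$ we have $U=\varrho_s*U$. Moving the Laplacian onto $\varrho_s$, we see that $|U|\le CM$ there, where $M\coloneqq\|v\|_{\L^\infty(B)}+s^2\|k\|_{\L^\infty(B)}$. Hence $|\nabla U(x)|\le CM/r$.

The function $z\coloneqq v-U$ satisfies $(\mu-\Delta)z=k$. If $\eta\in\C_c^\infty(B(x,r))$ is a cutoff function equal to $1$ on $B(x,r/2)$, then
\[
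\eta z=G*\big(\eta k-2\dv(z\nabla\eta)+z\Delta\eta\big).
\]
By~\eqref{Kernel}, $|z(x)|+s|\nabla z(x)|\le Cs^2\|k\|_{\L^\infty(B)}+C(s/r)M$. Here we also use the bound $s^2|\nabla^2G(y)|\le C\mathrm e^{-c|y|/s}$ for $|y|\ge s/2$ from the same lemma in~\cite{GT}.
\end{proof}

\subsection{The maximum principle and its consequences}

\begin{theorem}\label{Max}
Let $\lambda\in\S_\theta$, $h\in\L^\infty(\Omega)$, and $w=T_\lambda h$. Then
\begin{align}
\|w\|_\infty&\le Ct^2\|h\|_\infty,\label{MaxA}\\
|w^\circ|&\le Ct\,\delta\,m(\delta/t)^\alpha\|h\|_\infty\quad\text{in }\Omega,\label{MaxB}\\
\|(1+\delta/t)^\beta\nabla w\|_\infty&\le Ct\|(1+\delta/t)^\beta h\|_\infty,\qquad\beta\in\{0,1\}.\label{MaxC}
\end{align}
\end{theorem}

\begin{proof}
\textbf{Step 1: a holomorphic function.} Put $U\coloneqq w-\lambda^{-1}(\Delta w+h)$ in $\Omega$. By~\eqref{Weak}, $\int_\Omega U\Delta\varphi=0$ for all $\varphi\in\cC$. Thus $U$ is harmonic, and $\nabla^\perp\Re U$ annihilates $\nabla^\perp\cC=\C^\infty_{c,\sigma}(\Omega)$. By de Rham's theorem, $\nabla^\perp\Re U=\nabla\widetilde U$ for a real function $\widetilde U$ on $\Omega$. Hence $\Re U+\ii\widetilde U$ is holomorphic and single-valued. We claim that
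\begin{align}\label{Level}
\text{if $\delta(x)\ge a>0$, then $\Re U(x)=\Re U(y)$ for some $y$ with $\delta(y)=a$.}
\end{align}
This is clear if $\Re U$ is constant. Otherwise, let $y$ maximize $\widetilde U$ on the compact set $\{\delta\ge a,\ \Re U=\Re U(x)\}$. The open mapping theorem excludes $\delta(y)>a$.

\medbreak\noindent\textbf{Step 2: proof of~\eqref{MaxA}.} Let $M\coloneqq\|w\|_\infty<\infty$ and $b\coloneqq t^2\|h\|_\infty$. Let $\Lambda\ge L\ge2$ be constants to be chosen. If $\Lambda t>r_0/8$, then $M\le C\Lambda^2b$ by~\eqref{Energy}. So let $\Lambda t\le r_0/8$, in which case $t=|\lambda|^{-1/2}$. Lemma~\ref{Interior} with $\mu=\lambda$ and Lemma~\ref{Boundary} with $R=\Lambda t$ give
\begin{alignat*}{2}
|w(x)-U(x)|&\le C(L^{-1}M+b)&\qquad&\text{if }\delta(x)\ge Lt,\\
\min_j|w(x)-c_j(w)|&\le CL^{1+\alpha}\Lambda^{-\alpha}(M+\Lambda b)&&\text{if }\delta(x)\le Lt.
\end{alignat*}
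Combine these bounds with~\eqref{Level} for $a=Lt$. It follows that every value of $\Re w$ on $\IR^2$ lies within distance
\[
\kappa\coloneqq C(L^{-1}+L^{1+\alpha}\Lambda^{-\alpha})M+C_{L,\Lambda}b
\]
of one of the $N+1$ numbers $\Re c_j(w)$. The range of $\Re w$ is an interval containing $0$. Therefore $|\Re w|\le2(N+1)\kappa$. The same argument applies to $\Im w$, so $M\le4(N+1)\kappa$. Choose first $L$ and then $\Lambda$ so large that the coefficient of $M$ on the right is at most $1/2$. This proves~\eqref{MaxA}.

\medbreak\noindent\textbf{Step 3: proof of~\eqref{MaxB} and~\eqref{MaxC}.} Let $x_0\notin\Omega$ and $R=r_0t/8$. Use Lemma~\ref{Boundary} and~\eqref{MaxA} if $|y-x_0|\le R$, and~\eqref{MaxA} alone otherwise. This gives
\begin{align}\label{Decay}
|w(y)-w(x_0)|\le Ct|y-x_0|\,m(|y-x_0|/t)^\alpha\|h\|_\infty,\qquad y\ne x_0.
\end{align}
For $x\in\Omega$, let $x_0$ be a nearest point in the complement. If $\delta(x)\le R$, then $w^\circ(x)=w(x)-w(x_0)$, and~\eqref{MaxB} follows from~\eqref{Decay}. If $\delta(x)>R$, it follows from~\eqref{MaxA}.

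If $\delta(x)\ge4t$, then Lemma~\ref{Interior} with $\mu=\lambda$ and $r=\delta(x)/4$ yields
\[
|\nabla w(x)|\le Ct^2\delta(x)^{-1}\|h\|_\infty+Ct\|h\|_{\L^\infty(B(x,\delta(x)/2))}.
\]
If $\delta(x)<4t$, apply the lemma with $r=\delta(x)/2$, $\mu=r^{-2}$, $v=w-w(x_0)$, and $k=h+(\mu-\lambda)v$. The function $\mu v-\Delta v-k=\lambda(U-w(x_0))$ is harmonic. Moreover, $|\lambda|\le4\mu$, and $|v|\le Ctr\|h\|_\infty$ on $B(x,2r)$ by~\eqref{Decay}. Hence $|\nabla w(x)|\le Ct\|h\|_\infty$. The two cases together give~\eqref{MaxC}.
\end{proof}

The operator $T_\lambda$ acts on full Lebesgue spaces, so these estimates are easy to interpolate.

\begin{corollary}\label{Lp}
Let $2\le p\le\infty$, $\eps\coloneqq\min(2/p,1-2/p)$, $r>0$, and $h\in\L^p(\Omega)$. Then
\begin{align}
\|\nabla T_\lambda h\|_p&\le Ct\|h\|_p,\label{LpA}\\
\|m(\delta/t)^{-\eps}\nabla T_\lambda h\|_p&\le Ct\|(1+\delta/t)^{1-2/p}h\|_p,\label{LpB}\\
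\|(T_\lambda h)^\circ\|_{\L^p(\{\delta<r\})}&\le Crt\,m(r/t)^{\alpha(1-2/p)}\|h\|_p.\label{LpC}
\end{align}
\end{corollary}

\begin{proof}
For $p=2$, \eqref{LpA} and~\eqref{LpC} follow from~\eqref{Energy} and~\eqref{Hardy}. For $p=\infty$, they follow from Theorem~\ref{Max}, since $s\mapsto s\,m(s)^\alpha$ is increasing. The Riesz--Thorin theorem gives the other exponents.

The components of $\nabla T_\lambda h$ lie in $\W^{1,2}_0(\Omega)$. Hence~\eqref{Hardy} and~\eqref{Energy} give $\|(1+t/\delta)\nabla T_\lambda h\|_2\le Ct\|h\|_2$. Use this and~\eqref{MaxC} with $\beta=1$ in Stein's interpolation theorem~\cite{Stein} for the family
\[
(1+t/\delta)^{1-z}(1+\delta/t)^z\,\nabla T_\lambda\,(1+\delta/t)^{-z},\qquad0\le\Re z\le1 .
\]
The resulting estimate at $z=1-2/p$ implies~\eqref{LpB}.
\end{proof}

\section{Functional analytic properties of the Stokes operator}

\subsection{Resolvent estimates}\label{SecRes}

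Let $2\le p\le\infty$, and let $g\in X$ with $\nabla g\in\L^p$. Choosing $\psi=E_tg$ in~\eqref{Identity} and using~\eqref{Approx}, we obtain
\begin{align}\label{Split}
\lambda T_\lambda g=E_tg+T_\lambda h,\qquad\|h\|_p\le Ct^{-1}\|\nabla g\|_p .
\end{align}
Thus $|\lambda|\|\nabla T_\lambda g\|_p\le C\|\nabla g\|_p$ by~\eqref{Approx} and~\eqref{LpA}. The estimate~\eqref{LpA} also gives $\|\nabla T_\lambda g\|_p\le C\|g\|_p\le C\|\nabla g\|_p$. The constants depend only on $\theta$ and $r_0$. In view of~\eqref{Identity}, Theorem~\ref{Main}~(i) follows.

Let $1<p<2$, and let $\IP$ be bounded on $\L^p$, hence on $\L^{p'}$. For $f\in\L^2_\sigma(\Omega)$ and $F\in\L^{p'}(\Omega;\IC^2)$, we have
\begin{align}\label{Dual}
\int(\lambda+A_2)^{-1}f\cdot\overline F=\int f\cdot\overline{(\overline\lambda+A_2)^{-1}\IP F}.
\end{align}
So~\eqref{R} follows from the estimate for $p'$. This is the sufficiency in Theorem~\ref{Main}~(ii).

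Finally, let $p<\infty$ and assume~\eqref{R}. The operators $(\lambda+A_2)^{-1}$ then induce a pseudo-resolvent $R(\lambda)$ on $\L^p_\sigma(\Omega)$. For $f\in\C^\infty_{c,\sigma}(\Omega)$, we have $\lambda R(\lambda)f-f=R(\lambda)\Delta f\to0$ as $\lambda\to\infty$. Hence $\lambda R(\lambda)$ tends strongly to the identity, and $R(\lambda)=(\lambda+A_p)^{-1}$ for a densely defined operator $A_p$. By~\eqref{R}, this operator is invertible and sectorial of angle zero.

\subsection{Boundedness of the \texorpdfstring{$\H^\infty$}{H-infinity}-calculus}

We prove Theorem~\ref{Hinfty}. From now on, constants may depend on $p$. Fix $0<\omega<\pi/2$ and put $\Sigma_\omega\coloneqq\{z\ne0:|\arg z|<\omega\}$. Let $\Phi$ be holomorphic on $\Sigma_\omega$, with $|\Phi|\le1$ and with polynomial decay at $0$ and $\infty$. With the appropriate orientation of $\Gamma\coloneqq-\partial\Sigma_{\omega/2}$,
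\[
\Phi(A_2)\nabla^\perp g=\frac1{2\pi\ii}\int_\Gamma\Phi(-\lambda)\nabla^\perp T_\lambda g\dd\lambda,\qquad g\in\cC .
\]
We have to bound this in $\L^p$ by $C\|\nabla g\|_p$, with $C$ independent of $\Phi$, see~\cite[Prop.~5.3.4]{Haase}. Maximal regularity then follows from the Dore--Venni theorem~\cite{DV}, as $\L^p_\sigma(\Omega)$ is a UMD space and $A_p$ is invertible.

The case $p=2$ is the spectral theorem. If $p<2$, then $\IP$ is bounded on $\L^{p'}$ by Subsection~\ref{SecNec}, which is independent of the present one. This case therefore follows from that of $p'$ as in~\eqref{Dual}. So let $2<p<\infty$. By~\eqref{R}, it suffices to integrate over $\Gamma_1$, where $\Gamma_\tau\coloneqq\Gamma\cap\{|\lambda|>\tau\}$.

\subsection*{Step 1: truncated symbols}

For $\tau>0$, put
\[
\Phi_\tau(z)\coloneqq\frac1{2\pi\ii}\int_{\Gamma_\tau}\frac{\Phi(-\lambda)}{\lambda+z}\dd\lambda,\qquad z\in\Sigma_{\omega/4}\cup\{0\}.
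\]
Then $|\Phi_\tau|\le C$. Indeed, if $|z|\ge\tau/2$, then $\Phi(z)-\Phi_\tau(z)$ is the integral over $\Gamma\setminus\Gamma_\tau$, which is bounded by $C\tau/|z|$. If $|z|<\tau/2$, Cauchy's theorem replaces $\Gamma_\tau$ by an arc of $\{|\lambda|=\tau\}$. By Cauchy's estimates and Mikhlin's theorem, the operators $\Phi_\tau(-\Delta)$ are uniformly bounded on $\L^p(\IR^2)$.

For $g=\zeta_j$, we have $\lambda T_\lambda\zeta_j=\zeta_j+T_\lambda\Delta\zeta_j$. The first term contributes $\Phi_1(0)\nabla^\perp\zeta_j$. By~\eqref{LpA}, the second contributes at most $C\int_{\Gamma_1}|\lambda|^{-3/2}|\mathrm d\lambda|$ in norm. We may thus assume that $g\in\C_c^\infty(\Omega)$.

\subsection*{Step 2: decomposition into boundary layers}

For $k\ge1$, let
\[
g_k\coloneqq(\chi_{2^{-k}}-\chi_{2^{1-k}})g,\qquad\eta_k\coloneqq\chi_{2^{-1-k}}-\chi_{2^{2-k}},\qquad a_k\coloneqq\|\nabla g_k\|_p+2^k\|g_k\|_p .
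\]
Then $g=\sum_kg_k$ is a finite sum, $\eta_kg_k=g_k$, and $\eta_k$ is supported in $\{2^{-k}\le\delta\le2^{4-k}\}$. These layers have bounded overlap, so~\eqref{Hardy} gives $\sum_ka_k^p\le C\|\nabla g\|_p^p$.

For $\lambda\in\Gamma_1$, let $v_{k,\lambda}\coloneqq\lambda(\lambda-\Delta)^{-1}g_k$, with the resolvent taken on $\IR^2$. Define
\[
\psi_\lambda\coloneqq\sum_{2^kt<1}\eta_kv_{k,\lambda}\in\C_c^\infty(\Omega).
\]
By~\eqref{Identity}, $\lambda T_\lambda g=\psi_\lambda+T_\lambda h_\lambda$, where
\[
h_\lambda=\lambda\sum_{2^kt\ge1}g_k+\sum_{2^kt<1}\big(2\nabla\eta_k\cdot\nabla v_{k,\lambda}+v_{k,\lambda}\Delta\eta_k\big).
\]
The contribution of $\psi_\lambda$ is $\nabla^\perp$ applied to
\[
\frac1{2\pi\ii}\int_{\Gamma_1}\Phi(-\lambda)\psi_\lambda\frac{\mathrm d\lambda}\lambda=\sum_k\eta_k\Phi_{4^k}(-\Delta)g_k .
\]
By Step~1 and the bounded overlap, its $\L^p$-norm is at most $C(\sum_ka_k^p)^{1/p}$.

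\subsection*{Step 3: the remainder}

By~\eqref{Kernel}, $\|\nabla v_{k,\lambda}\|_p+2^k\|v_{k,\lambda}\|_p\le Ca_k$. Therefore
\[
t\|(1+\delta/t)^{1-2/p}h_\lambda\|_p\le C\sum_{2^kt\ge1}\frac{a_k}{2^kt}+C\sum_{2^kt<1}(2^kt)^{2/p}a_k\le C\sum_km(2^kt)^{2/p}a_k .
\]
The number $\eps$ in~\eqref{LpB} is positive, so $\int_0^1m(\delta(x)/t)^{\eps p'}\dd t/t\le C$ for all $x\in\Omega$. H\"older's inequality in $\lambda$ and~\eqref{LpB} now give
\begin{align*}
\Big\|\int_{\Gamma_1}|\nabla T_\lambda h_\lambda|\frac{|\mathrm d\lambda|}{|\lambda|}\Big\|_p^p
&\le C\int_{\Gamma_1}\|m(\delta/t)^{-\eps}\nabla T_\lambda h_\lambda\|_p^p\frac{|\mathrm d\lambda|}{|\lambda|}\\
&\le C\int_0^1\Big(\sum_km(2^kt)^{2/p}a_k\Big)^p\frac{\mathrm dt}t\le C\sum_ka_k^p .
\end{align*}
This proves Theorem~\ref{Hinfty}.\qed

\subsection{Necessity of the Helmholtz decomposition}\label{SecNec}

For $F\in\L^2(\Omega;\IC^2)$, define $PF\in X$ by $(PF,g)=\int F\cdot\overline{\nabla g}$ for all $g\in X$. Then $\nabla^\perp PF=\IP(-F_2,F_1)$. For $2<q<\infty$, the projection $\IP$ is bounded on $\L^q$ as soon as
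\begin{align}\label{Dirichlet}
\|\nabla v\|_q\le C\|F\|_q\quad\text{whenever }v\in\W^{1,2}_0(\Omega)\text{ and }\Delta v=\dv(F)\text{ in }\Omega .
\end{align}
Indeed, $|c_j(PF)|\le C\|F\|_2$, and~\eqref{Dirichlet} applies to $v=(PF)^\circ$ with the field $F-\sum_jc_j(PF)\nabla\zeta_j$.

We need an inequality that remains true for $p=1$. The modification of the Cauchy kernel in its proof goes back to Mergelyan, compare~\cite[Chap.~20]{Rudin}.

\begin{lemma}\label{Mergelyan}
For $1\le p\le2$, $0<t\le1$, and $\psi\in\cC$, we have
\[
\|\nabla(\psi-E_t\psi)\|_p+t^2\|\nabla\Delta E_t\psi\|_p\le Ct\|\Delta\psi\|_p .
\]
\end{lemma}

\begin{proof}
Writing $\psi$ as a Newtonian potential gives $|c_j(\psi)|+\|\psi\|_p+\|\nabla\psi\|_p\le C\|\Delta\psi\|_p$. Since $E_t\zeta_j=\zeta_j$, we may assume that $\psi\in\C_c^\infty(\Omega)$, and also that $\psi$ is real. We claim that
\begin{align}\label{Layer}
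r^{-1}\|\psi\|_{\L^p(\{\delta<r\})}+\|\nabla\psi\|_{\L^p(\{\delta<r\})}\le Cr\|\Delta\psi\|_p,\qquad r>0 .
\end{align}
Only $r<r_0/4$ needs an argument. Identify $\IR^2$ with $\IC$. Let $0<\delta(x)<r$, and let $a\in K_j$ be a point of the complement nearest to $x$. There is a continuum $K\subset K_j\cap\overline{B(a,r)}$ that joins $a$ to a point $b$ with $|a-b|=r$. The unbounded component of $\IC\setminus K$ contains $\Omega$. On this component, define the holomorphic functions
\[
\gamma_\pm(y)\coloneqq y-\frac{a+b}2\pm\sqrt{(y-a)(y-b)},
\]
where the root is asymptotic to $y$ at infinity. Then $|\gamma_\pm(y)|\le C(r+|y-x|)$ and $|\gamma_+\gamma_-|=r^2/4$. Moreover, $|\gamma_+(y)|\ge|y-(a+b)/2|$ for $|y-a|>2r$. Hence $|\gamma_+(y)|$ is comparable to $r+|y-x|$ on $\Omega$. The Cauchy--Pompeiu formula for $\gamma_+^{-2}(\partial_1-\ii\partial_2)\psi\in\C_c^\infty(\Omega)$ gives
\[
|\nabla\psi(x)|\le C\int\frac{r^2|\Delta\psi(y)|}{|x-y|(r+|x-y|)^2}\dd y .
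\]
Young's inequality now yields the gradient bound in~\eqref{Layer}. For the other bound, cover $\{0<\delta<r\}$ by discs of radius $2r$ that are centered outside $\Omega$ and have bounded overlap, and apply~\eqref{Poincare}.

Put $\varphi\coloneqq\chi_t\psi$. By~\eqref{Layer}, $t^{-1}\|\nabla(\psi-\varphi)\|_p+\|\Delta\varphi\|_p\le C\|\Delta\psi\|_p$. Since $\varrho_t$ is radial, $\nabla(\varphi-\varrho_t*\varphi)$ is the convolution of $\Delta\varphi$ with $y(2\pi|y|^2)^{-1}\int_{|z|>|y|}\varrho_t(z)\dd z$. This kernel has $\L^1$-norm at most $t$. Finally, $\|\nabla\Delta(\varrho_t*\varphi)\|_p\le Ct^{-1}\|\Delta\varphi\|_p$.
\end{proof}

To complete the proof of Theorem~\ref{Main}, let $1\le p<2$ and $q=p'$. Assume~\eqref{R}, which we use only for real $\lambda=t^{-2}\ge1$. Define commuting self-adjoint operators on $X$, and a dual norm, by
\[
J_t\coloneqq\lambda T_\lambda,\qquad Q_t\coloneqq(1-J_t)J_t,\qquad\|v\|_*\coloneqq\sup\{|(v,g)|:g\in X,\ \|\nabla g\|_p\le1\}.
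\]
The operators $J_t$ are uniformly bounded for the norm $\|\nabla\cdot\|_p$ by assumption, and for $\|\nabla\cdot\|_q$ by Theorem~\ref{Main}~(i). Testing with $g=v$ shows that $\|\nabla v\|_2\le C\|v\|_*$. If $v\in\W^{1,2}_0(\Omega)$ and $\Delta v=\dv(F)$ with $F\in\L^q$, then $\|v\|_*<\infty$, because
\begin{align}\label{Finite}
(v,g)=\int F\cdot\overline{\nabla g^\circ}-\sum_j\overline{c_j(g)}\int v\Delta\zeta_j .
\end{align}

\subsection*{Step 1: an estimate at a single frequency}

We show that
\begin{align}\label{Frequency}
\|\nabla Q_tv\|_q\le C\|v\|_*,\qquad v\in X.
\end{align}
Let $\psi\in\cC$. Then $\Delta E_t\psi\in\C_c^\infty(\Omega)$, and~\eqref{Identity} gives
\[
(1-J_t)\psi=(1-J_t)(\psi-E_t\psi)-t^2J_t\Delta E_t\psi .
\]
Thus~\eqref{R} and Lemma~\ref{Mergelyan} yield $\|\nabla(1-J_t)\psi\|_p\le Ct\|\Delta\psi\|_p$. By density, this holds for all $\psi\in V$.

Take $\psi=J_tPF$ with $F\in\L^2(\Omega;\IC^2)$. For $h\in\L^q(\Omega)$, the symmetry of the form in~\eqref{Weak} gives
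\[
-\int h\,\overline{\Delta\psi}=\lambda(T_\lambda h,PF)=\lambda\int\nabla T_\lambda h\cdot\overline F .
\]
By~\eqref{LpA}, $t\|\Delta\psi\|_p\le C\|F\|_p$. Consequently, $\|\nabla Q_tPF\|_p\le C\|F\|_p$. Since $\int\nabla Q_tv\cdot\overline F=(v,Q_tPF)$, the estimate~\eqref{Frequency} follows.

\subsection*{Step 2: an estimate in a single boundary layer}

We show that
\begin{align}\label{Single}
\|v^\circ\|_{\L^q(\{\delta<r\})}\le Cr\|v\|_*,\qquad v\in X,\ 0<r\le1 .
\end{align}
Put $\sigma\coloneqq\alpha(1-2/q)>0$. Let $g\in X$ with $\nabla g\in\L^q$, and write $J_tg=E_tg+T_\lambda h$ as in~\eqref{Split}. Then
\[
(J_tg)^\circ=(T_\lambda h)^\circ\ \text{ on }\{\delta<t\},\qquad(g-J_tg)^\circ=(g-E_tg)-(T_\lambda h)^\circ .
\]
If $t\ge r$, use the first identity with $(1-J_t)g$ in place of $g$. If $t<r$, use the second with $J_tg$ in place of $g$. By~\eqref{LpC} and~\eqref{Approx}, in both cases
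\[
\|(Q_tg)^\circ\|_{\L^q(\{\delta<r\})}\le Cr\,m(r/t)^\sigma\|\nabla g\|_q .
\]
By the spectral theorem, $t\partial_tJ_t=-2Q_t$, and $J_t\to1$ strongly as $t\to0$. Differentiating $3J_t^2-2J_t^3$, we obtain
\[
v=(3-2J_1)J_1^2v+12\int_0^1Q_t^2v\,\frac{\mathrm dt}t
\]
as an improper integral in $X$. The preceding bound with $g=Q_tv$, together with~\eqref{Frequency} and Fatou's lemma, controls the integral. For the first term, use~\eqref{Hardy} and the estimate $\|\nabla J_1^2v\|_q\le C\|J_1v\|_q\le C\|v\|_2\le C\|v\|_*$, which follows from~\eqref{LpA} and~\eqref{Energy}. This proves~\eqref{Single}.

\subsection*{Step 3: summation over the layers for \texorpdfstring{$p>1$}{p>1}}

We verify~\eqref{Dirichlet}. Let $v$ and $F\in\L^q$ be as there. By Sobolev's inequality, $\|v\|_q\le C\|\nabla v\|_2\le C\|F\|_q$. For $k\in\IZ$, put
\[
\Omega_k\coloneqq\{2^{-k-1}\le\delta<2^{-k}\},\qquad a_k\coloneqq\int_{\Omega_k}|v/\delta|^q,\qquad b_k\coloneqq\int_{\Omega_k}(|F|^q+|v|^q).
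\]
The sequence $(a_k)$ is bounded, by~\eqref{Finite} and~\eqref{Single}. Interior Calder\'on--Zygmund estimates on the discs $B(x,\delta(x)/4)$ give
\begin{align}\label{CZ}
\int_{\Omega_k}|\nabla v|^q\le C\sum_{|i-k|\le1}(a_i+b_i).
\end{align}
Fix $k$ and an integer $L\ge2$, and let $\eta\coloneqq\max(0,1-L^{-1}|\log_2(2^k\delta)|)$. Then $\eta\ge1/2$ on $\Omega_k$, $|\nabla\eta|\le2/(L\delta)$, and $\eta$ vanishes outside $O\coloneqq\bigcup_{|i-k|\le L}\Omega_i$. For $g\in X$,
\[
(\eta v,g)=\int F\cdot\nabla(\eta\overline{g^\circ})+\int\big(v\overline{\nabla g^\circ}-\overline{g^\circ}\nabla v\big)\cdot\nabla\eta-\sum_j\overline{c_j(g)}\int\eta v\Delta\zeta_j .
\]
Since $p>1$, Hardy's inequality~\eqref{Hardy} shows that
\[
\|\eta v\|_*\le C\big\||F|+|v|\big\|_{\L^q(O)}+CL^{-1}\big\||\nabla v|+|v|/\delta\big\|_{\L^q(O)}.
\]
Apply~\eqref{Single} to $\eta v$ with $r=2^{-k}$, and use~\eqref{CZ}. With $C$ independent of $k$ and $L$, we get
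\[
a_k\le C\sum_{|i-k|\le L+1}b_i+CL^{-q}\sum_{|i-k|\le L+1}a_i .
\]
For $k<0$ this is trivial, as $\Omega_k$ is empty. Choose $L$ such that $C(2L+3)L^{-q}\le1/2$. The last term is then a positive convolution operator applied to $(a_k)$, of norm at most $1/2$ on both $\ell^1$ and $\ell^\infty$. Since $(a_k)$ is bounded, iteration gives $\sum_ka_k\le C\sum_kb_k\le C\|F\|_q^q$. Together with~\eqref{CZ}, this proves~\eqref{Dirichlet} and Theorem~\ref{Main}~(ii).

\subsection*{Step 4: the case \texorpdfstring{$p=1$}{p=1}}

Let $B\subset\Omega$ be a disc that touches $\partial\Omega$ at $x_0$. Let $v\in\W^{1,2}_0(\Omega)$ solve
\[
-\Delta v=\frac1{|x-x_0|}=\dv\frac{x-x_0}{|x-x_0|}.
\]
By~\eqref{Finite} and~\eqref{Single} with $q=\infty$, we have $|v|\le C\delta$. On the other hand, $v\ge0$, so $v(x)\ge\int_BG_B(x,y)|y-x_0|^{-1}\dd y$, where $G_B$ is the Green function of $B$. Let $x\to x_0$ along the radius of $B$. Then $G_B(x,y)/\delta(x)$ tends to the Poisson kernel with pole $x_0$, which is at least $c|y-x_0|^{-1}$ in a sector with vertex $x_0$. By Fatou's lemma, $v(x)/\delta(x)\to\infty$. This contradiction proves Theorem~\ref{Main}~(iii).\qed

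\section{A counterexample of infinite connectivity}\label{SecCounter}

\noindent Many tiny holes can stop the flow while hardly restricting the force. This effect is familiar from homogenization~\cite{Allaire}, and we use it to drive the flow through a narrow gap. Let $Q\coloneqq(-3,3)^2$ and $W_d\coloneqq(-d,d)\times(0,2d)$.

\begin{lemma}\label{Block}
There are $c,C>0$ with the following property. For each $0<d<1/4$, there exist $\lambda>0$, a finite union $Z\subset Q$ of disjoint closed discs, and fields $f_s\in\C^\infty_{c,\sigma}(Q\setminus Z)$, $s\in\{2d,1/2\}$, with
\begin{align}\label{Force}
|f_s(x)|\le Cs(s+|x|)^{-2},
\end{align}
such that, in every bounded domain $\Omega$ with $\Omega\cap Q=Q\setminus Z$, the fields $v_s\coloneqq\lambda(\lambda+A_2)^{-1}f_s$ satisfy
\begin{align}\label{Flux}
\|v_s\|_{\L^1(Q)}>c/|\log d|,\qquad\|v_s\|_{\L^1(W_d)}>cd/|\log d| .
\end{align}
\end{lemma}

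\begin{proof}
\textbf{Step 1: a domain with a narrow gap.} Let $\Xi$ be the rectangle $(-2,2)\times(0,2)$ with the triangle $K\coloneqq\{|x_1|+d\le x_2\le1\}$ removed. Let $\omega$ be harmonic in $\Xi$, equal to $1$ on $K$, and equal to $0$ outside the rectangle. Let $d_0$ and $d_1$ be the distances to the complement of the rectangle and to $K$. The gradient of $d_0/(d_0+d_1)$ is at most $1/(d_0+d_1)\le C/(d+|x|)$ in $\Xi$. By Dirichlet's principle, $\mathcal E\coloneqq\|\nabla\omega\|_2^2\le C|\log d|$. Integration along vertical lines gives $\|\nabla\omega\|_1\ge1$ and $\|\nabla\omega\|_{\L^1(W_d)}\ge2d$.

Let $a\coloneqq(0,s)$. Cut off the function $(2\pi)^{-1}\log(|x+a|/|x-a|)$ in the discs $B(\pm a,s/4)$ and outside $[-5/2,5/2]^2$. This does not change it near $\overline\Xi$, and it produces $g\in\C_c^\infty(Q)$ such that $f\coloneqq\nabla^\perp g$ satisfies~\eqref{Force}. If $\varphi\in\C_c^\infty(\IR^2)$ and $\supp\nabla\varphi\subset\Xi$, then
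\[
\int\nabla g\cdot\nabla\varphi=\varphi(a)-\varphi(-a)=\varphi|_K=\mathcal E^{-1}\int\nabla\omega\cdot\nabla\varphi .
\]
Thus $\IP_\Xi f=\mathcal E^{-1}\nabla^\perp\omega$, where the subscript indicates the domain. As $\lambda\to\infty$, the field $v\coloneqq\lambda(\lambda+A_{2,\Xi})^{-1}\IP_\Xi f$ tends to $\IP_\Xi f$ in $\L^2$. Fix $\lambda$ so large that $v$ satisfies~\eqref{Flux} for both values of $s$.

\medbreak\noindent\textbf{Step 2: perforation.} Consider the open squares of the grid $n^{-1}\IZ^2$ that lie in $Q\setminus\overline\Xi$. Let $Z_n$ be the union of the closed discs of radius $n^{-3/2}$ about their centers $y$. Let $\eta\in\C_c^\infty(B(0,2))$ equal $1$ near $\overline{B(0,1)}$, and put
\[
f^{(n)}\coloneqq\nabla^\perp\Big(g-\sum_y\eta\big(n^{3/2}(\cdot-y)\big)(g-g(y))\Big).
\]
For large $n$, this field lies in $\C^\infty_{c,\sigma}(Q\setminus Z_n)$, satisfies~\eqref{Force}, and equals $f$ in $\Xi$.

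Let $\Omega^{(n)}$ be any bounded domains with $\Omega^{(n)}\cap Q=Q\setminus Z_n$, and let $v^{(n)}\coloneqq\lambda(\lambda+A_{2,\Omega^{(n)}})^{-1}f^{(n)}$. These fields are bounded in $\W^{1,2}(\IR^2)$. They vanish on a fraction $\pi/n$ of each selected square $S$, so $\|v^{(n)}\|_{\L^2(S)}\le Cn^{-1/2}\|\nabla v^{(n)}\|_{\L^2(S)}$. Every weak limit is therefore solenoidal and vanishes in $Q\setminus\overline\Xi$. Since $\Xi$ is a bounded Lipschitz domain, the restriction of the limit to $\Xi$ lies in $\W^{1,2}_{0,\sigma}(\Xi)$. Testing with $\C^\infty_{c,\sigma}(\Xi)$ identifies it as $v$. Hence $v^{(n)}\to v$ in $\L^2(Q)$. As the domains $\Omega^{(n)}$ were arbitrary, $Z=Z_n$ and $f_s=f^{(n)}$ have the required property for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Counter}]
Choose squares with disjoint closures in $\ID$ that accumulate only at one point of $\partial\ID$. Place in the $k$th square a rescaled copy of the set $Z$ for $d=2^{-k-2}$, and remove all these sets from $\ID$. The result is a bounded domain. The quotient $\lambda\|(\lambda+A_2)^{-1}f\|_p/\|f\|_p$ is invariant under rescaling. By Lemma~\ref{Block} and H\"older's inequality,
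\[
\frac{\|v_{1/2}\|_p}{\|f_{1/2}\|_p}\ge\frac{c\,d^{2/p-1}}{|\log d|}\quad\text{if }p>2,\qquad
\frac{\|v_{2d}\|_p}{\|f_{2d}\|_p}\ge\frac{c_p\,d^{1-2/p}}{|\log d|^2}\quad\text{if }1\le p<2 .
\]
Both lower bounds tend to infinity as $d\to0$.
\end{proof}

\appendix
\section{The proof of Corollary~\ref{Universal}}

\noindent Let $2<q<4$ and assume~\eqref{B}. We verify~\eqref{Dirichlet} by passing to a weighted estimate through conformal mapping, as in~\cite{Hed}. Let $\mathcal S$ be the class of univalent functions $\psi$ on $\ID$ with $\psi(0)=0$ and $\psi'(0)=1$.

\subsection*{Step 1: a uniform bound}

We claim that
\begin{align}\label{Uniform}
\sup_{\psi\in\mathcal S}\int_{\ID}|\psi'|^{2-s}<\infty,\qquad s\in\{q,q'\}.
\end{align}
Feng and MacGregor~\cite{FM} proved that $\int_0^{2\pi}|\psi'(r\mathrm e^{\ii\vartheta})|^\tau\dd\vartheta\le C_\tau(1-r)^{1-3\tau}$ for $\psi\in\mathcal S$ and $\tau>2/5$. Since $0<2-q'<2/3$, this and H\"older's inequality settle $s=q'$. For $s=q$, the passage from~\eqref{B} to a uniform bound is of a well-known type, compare~\cite{CM}. We include an argument.

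For $\psi\in\mathcal S$, the function $\Psi(z)\coloneqq1/\psi(1/z)$ maps $\{|z|>1\}$ conformally onto the complement of a continuum $K_\Psi\subset\overline{B(0,4)}$. By the maximum principle, $|\Psi(z)-z|\le5$, and hence $|\psi'(1/z)|\ge c|\Psi'(z)|$. Suppose that~\eqref{Uniform} fails for $s=q$. By the distortion theorem and a rotation, $\int_H|\Psi'|^{2-q}$ then takes arbitrarily large values, where $H\coloneqq\{1<|z|<2,\ \Im z>0\}$.

Given such maps $\Psi_n$, $n\ge1$, remove from $\IC$ the closed, connected, unbounded sets
\[
100n+\big(K_{\Psi_n}\cup\Psi_n(-\ii(1,\infty))\big).
\]
The component $D$ of the remainder that contains $\{\Im z>4\}$ is simply connected. Let $\varphi\colon D\to\ID$ be conformal with $\varphi(5\ii)=0$. The function $G_n\coloneqq-\log|\varphi(100n+\Psi_n)|$ is positive and harmonic in $\{|z|>1,\ \Im z>-1,\ |\Re z|<3\}$. Comparison with the Green function of $\{\Im z>4\}$ gives $G_n(10\ii)\ge\eps_n$, where $\eps_n\in(0,1)$ depends only on $n$. By Harnack's inequality and Hopf's lemma, $G_n(z)\ge c\eps_n(|z|-1)$ on $H$. Koebe's theorem gives
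\[
4|\varphi'(y)|\dist(y,\partial D)\ge1-|\varphi(y)|,\qquad\dist(\Psi_n(z),K_{\Psi_n})\le4(|z|-1)|\Psi_n'(z)| .
\]
Thus $|\varphi'(100n+\Psi_n)|\ge c\eps_n/|\Psi_n'|$ on $H$, and $\int_D|\varphi'|^q\ge(c\eps_n)^q\int_H|\Psi_n'|^{2-q}$ for every $n$. We may choose the $\Psi_n$ so that the right-hand side is unbounded, contradicting~\eqref{B}.

\subsection*{Step 2: simply connected domains}

Let $\Psi$ now map the upper half-plane conformally onto a bounded domain $D$. Let $B^+$ be the upper half of $B(a,r)$, where $a\in\IR$. Compose $\Psi$ with a M\"obius map from $\ID$ that sends $0$ to $a+\ii r$, and normalize. Then~\eqref{Uniform} gives
\[
r^{-2}\int_{B^+}|\Psi'|^{2-s}\le C|\Psi'(a+\ii r)|^{2-s},\qquad s\in\{q,q'\}.
\]
On discs far from $\IR$ relative to their radius, $|\Psi'|$ is comparable to a constant. Since $(2-q)(1-q')=2-q'$, the even extension of $|\Psi'|^{2-q}$ is a Muckenhoupt weight of class $\mathrm A_q$, with a constant independent of $D$.

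Let $v\in\W^{1,2}_0(D)$ and $\Delta v=\dv(F)$. Then $\widetilde v\coloneqq v\circ\Psi$ solves $\Delta\widetilde v=\dv(\widetilde F)$ with $|\widetilde F|=|\Psi'||F\circ\Psi|$. After odd reflection of $\widetilde v$ and the corresponding reflection of $\widetilde F$, we have $\nabla\widetilde v=\nabla\Delta^{-1}\dv(\widetilde F)$ on $\IR^2$. This singular integral is bounded on $\L^q$ with an $\mathrm A_q$-weight~\cite{CF}. Changing variables back gives $\|\nabla v\|_{\L^q(D)}\le C_q\|F\|_{\L^q(D)}$.

\subsection*{Step 3: conclusion}

Let $v$ and $F$ be as in~\eqref{Dirichlet}, so that $\|v\|_q\le C\|F\|_q$. If $B$ is a disc of diameter less than $r_0$, then the complement of $\Omega\cap B$ is connected. Hence every component of $\Omega\cap B$ is simply connected. For $\eta\in\C_c^\infty(B)$, we have $\eta v\in\W^{1,2}_0(\Omega\cap B)$ and
\[
\Delta(\eta v)=\dv(\eta F+2v\nabla\eta)-F\cdot\nabla\eta-v\Delta\eta .
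\]
Integrating the last two terms in $x_1$, we write the right-hand side as the divergence of a field of $\L^q(B)$-norm at most $C\|F\|_q$. Apply Step~2 on each component and sum. A finite partition of unity gives~\eqref{Dirichlet}, and Theorems~\ref{Main} and~\ref{Hinfty} apply.

Finally, let $\Omega=\ID\setminus[0,1)$ and $v\coloneqq\eta\Im\sqrt z$, where $0<\arg z<2\pi$ and $\eta\in\C_c^\infty(\ID)$ equals $1$ near $0$. Then $v\in\W^{1,2}_0(\Omega)=X$, and $\Delta v$ is bounded in $\Omega$. Thus $v=PF$ for a bounded field $F$, while $\nabla v\notin\L^4$. So $\IP$ is unbounded on $\L^q$ for all $q\ge4$, and~\eqref{R} fails for $1\le p\le4/3$ by Theorem~\ref{Main}.\qed

\end{document}
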